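\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[Large remainders]{Large eta and Weyl remainders in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\delta>0$ we construct a closed, smooth, negatively curved surface whose Weyl remainder is not $O(\lambda^{1-\delta})$. Its unit tangent bundle is a metric contact manifold with Anosov Reeb flow, on which the remainder in the semiclassical limit formula for the eta invariant is not $O(h^{\delta})$. Thus neither the logarithmic estimate of B\'erard nor that of Savale can be improved by a universal power. The geodesic flows of these surfaces contain exact copies of large horseshoes of cat maps.
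\end{abstract}

\maketitle

\section{Introduction}

The eta invariant \cite{APS} measures the asymmetry of the spectrum of a Dirac operator. Its behavior in a strong magnetic field along a contact form became of interest through Taubes's proof of the Weinstein conjecture \cite{Taubes}, and its leading asymptotics were found by Savale \cite{Sav14,Sav17,Sav18}. In \cite{Sav20} he estimated the remainder by the recurrence of the Reeb flow. For an Anosov flow the gain is a logarithm, just as in B\'erard's estimate \cite{Berard} for the Weyl law in negative curvature. In both results the logarithm is the Ehrenfest time, at which the proofs stop. One may therefore suspect that hyperbolicity really gains a definite power. We show that it does not, for either problem.

We now set up the statements. Let $(\Sigma,g)$ be a closed, connected, oriented surface with a $C^\infty$ metric of curvature $K<0$. Its unit tangent bundle $X$ carries the Liouville form $a$, whose Reeb field $R$ generates the geodesic flow. This flow is Anosov, and the Sasaki metric makes $X$ a metric contact manifold in the sense of \cite{Sav20}. Let $D$ be the Dirac operator of the spin structure given by the canonical framing of $X$, and put
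\[
D_h\coloneqq hD+ic(a),\qquad h\in(0,1],
\]
where $c$ is Clifford multiplication. By \cite[Cor.~3]{Sav20} there is a constant $\eta_\infty$, a universal multiple of the volume, with
\begin{equation}\label{eq:savale}
h\,\eta(D_h)=\eta_\infty+\mathcal R(h),\qquad \mathcal R(h)=O\left(|\ln h|^{-1}\right).
\end{equation}

\begin{thm}\label{thm:eta}
For every $\delta>0$ there is a closed surface with a $C^\infty$ metric of negative curvature such that
\[
\limsup_{h\to0}\,h^{-\delta}\,|\mathcal R(h)|=\infty .
\]
\end{thm}

Next let $\lambda_j^2$, with $\lambda_j\geq0$, be the eigenvalues of the Laplacian $\Delta$ of $\Sigma$. B\'erard's theorem states that
\begin{equation}\label{eq:berard}
N(\lambda)\coloneqq\#\{j\,|\,\lambda_j\le\lambda\}=\frac{\area(\Sigma)}{4\pi}\lambda^2+\mathcal E(\lambda),\qquad \mathcal E(\lambda)=O\left(\frac{\lambda}{\ln\lambda}\right).
\end{equation}

\begin{thm}\label{thm:weyl}
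For every $\delta>0$ there is a closed surface with a $C^\infty$ metric of negative curvature such that
\[
\limsup_{\lambda\to\infty}\,\lambda^{\delta-1}\,|\mathcal E(\lambda)|=\infty .
\]
It can be taken to be the surface of Theorem \ref{thm:eta}.
\end{thm}

By integration, the pointwise Weyl law on this surface cannot have a uniform remainder $O(\lambda^{1-\delta})$ either.

Both theorems come from short intervals containing too many eigenvalues. What we disprove is the one-sided bound
\begin{equation}\label{eq:onesided}
\mathcal E(\lambda+s)-\mathcal E(\lambda)\le C\lambda^{1-\delta},\qquad\forall\lambda\ge1,\ s\in[0,1].
\end{equation}
Its failure is caused by one piece of the surface. The rest is arbitrary, up to the choice of a single real parameter.

\begin{thm}\label{thm:main}
For every $\delta\in(0,1)$ there is a compact, connected, oriented, negatively curved surface $\Sigma_0$ with smooth boundary having the following property. Let $(\Sigma,g)$ be any closed negatively curved surface containing $\Sigma_0$ isometrically. Let $V\ge0$ be a smooth function with zero set $\Sigma_0$, and let $I$ be a compact interval of positive length on which $g_\theta\coloneqq e^{2\theta V}g$ is negatively curved. Then \eqref{eq:onesided} fails for $g_\theta$, with every constant $C$, for a residual set of $\theta\in I$.
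\end{thm}

To our knowledge, the largest Weyl remainder previously known on a negatively curved surface is Selberg's $\mathcal E(\lambda)=\Omega(\lambda^{1/2}/\ln\lambda)$ for certain arithmetic surfaces \cite{Hejhal}. Randol \cite{Randol} conjectured the upper bound $O(\lambda^{1/2+\epsilon})$ in constant curvature. Theorem \ref{thm:weyl} shows that in variable curvature such a statement fails with $1/2$ replaced by any exponent below one. For a general negatively curved surface, Jakobson, Polterovich and Toth \cite{JPT} proved a lower bound by a power of $\ln\lambda$. For typical metrics a power saving is expected, and Canzani and Galkowski \cite{CG} proved a logarithmic one.

Our metrics are special on $\Sigma_0$, so they do not contradict the expectation for typical metrics. They also depend on $\delta$. We do not decide whether every fixed surface has a power saving of its own, nor whether the logarithms in \eqref{eq:savale} and \eqref{eq:berard} are ever attained.

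The mechanism is borrowed from quantum cat maps \cite{HB}. For special values of Planck's constant, these have a period of only twice the Ehrenfest time, and hence very degenerate spectra \cite{BDB,FNDB}. A cat map cannot be the return map of a Reeb flow, since the symplectic form of the torus is not exact. We show that a horseshoe of almost full dimension in a cat map can nevertheless be realized exactly by geodesics in negative curvature. The starting point is that two Killing fields spanning the affine algebra provide Darboux coordinates on the space of hyperbolic geodesics. Two Abel inversions then give a closed geodesic whose return map is exactly linear in coordinates adapted to a local Killing field. Inserting thin strips along this field produces the linear code of Percival and Vivaldi \cite{PV}. The resulting closed geodesics have lengths in an arithmetic progression of unusually large step.

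To detect these geodesics we need a trace formula at arbitrary multiples of the Ehrenfest time. Long time trace formulas appear in \cite{Faure,Moy}, and related WKB estimates in \cite{AN}. We prove the version we need directly, with an average in $\theta$ that removes all other closed geodesics. The passage to the eta invariant uses quasimodes built from the ladder operators of Guillemin and Kazhdan \cite{GK}.

Section \ref{sec:prelim} contains the formula for the Dirac operator and two lemmas on surfaces. The trace expansion is proved in Section \ref{sec:trace}. Section \ref{sec:remainder} relates \eqref{eq:onesided} to the eta invariant and to the wave trace. In Section \ref{sec:examples} we construct $\Sigma_0$ and prove the three theorems.

\section{Preliminaries}\label{sec:prelim}

We fix a cutoff $\rho\in C_c^\infty((-1,1);[0,1])$ equal to one on $[-\frac12,\frac12]$.

\subsection{The Dirac operator of the unit tangent bundle}

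Let $e_1$ generate the rotation of the fibers of $X$, and put $e_2=-R$ and $e_3=[e_1,e_2]$. These fields are divergence free and orthonormal for the Sasaki metric. They satisfy
\[
[e_1,e_2]=e_3,\qquad[e_3,e_1]=e_2,\qquad[e_2,e_3]=Ke_1 .
\]
The frame identifies spinors with $\mathbb C^2$-valued functions. In terms of the Pauli matrices we take $c(e_1)=-i\sigma_1$, $c(e_2)=-i\sigma_3$ and $c(e_3)=-i\sigma_2$, so that $c(e_1)c(e_2)c(e_3)=1$. The opposite convention only changes the sign of $\eta$. Koszul's formula gives $D=\sum_j c(e_j)e_j+\frac14(2+K)$. Hence, with $r=h^{-1}$,
\begin{equation}\label{eq:dirac}
D(r)\coloneqq h^{-1}D_h=\begin{pmatrix}P-r&Z^*\\ Z&r-P\end{pmatrix}+\frac{2+K}4,\qquad P=-ie_2,\quad Z=-ie_1+e_3 .
\end{equation}
The operators $D(r)$ and $D_h$ have the same eta invariant.

Let $0<r_-<r_+$ with $D(r_\pm)$ invertible, and let $\mathrm{sf}$ be the spectral flow of $D(r)$ over $[r_-,r_+]$. The index theorem \cite{APS} on $[r_-,r_+]\times X$ gives
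\begin{equation}\label{eq:aps}
\left|\frac{\eta(D(r_+))-\eta(D(r_-))}2-\mathrm{sf}\right|=\frac{r_+^2-r_-^2}{8\pi^2}\left|\int_Xa\wedge da\right|=\frac{\area(\Sigma)}{4\pi}\left(r_+^2-r_-^2\right).
\end{equation}

\subsection{Warped products}

Consider a metric
\begin{equation}\label{eq:warped}
w(f)^2df^2+f^2d\phi^2,\qquad f,w>0 .
\end{equation}
Its curvature is $w'/(fw^3)$. Along a unit speed geodesic the momentum $m=f^2\dot\phi$ is constant. If $m>0$, then $f\geq m$. A point where $f=m$ is a nondegenerate minimum of $f$ along the geodesic, and we say that the geodesic \emph{turns} there. On either side of this point
\begin{equation}\label{eq:clairaut}
\left|\frac{d\phi}{df}\right|=\frac{m\,w(f)}{f\sqrt{f^2-m^2}} .
\end{equation}
This is linear in $w$, so turning points can be displaced by solving Abel's equation.

\begin{lem}\label{lem:abel}
Let $w>0$ and $w'<0$ near $m_0>0$. Let $E$ be smooth near $m_0$, with $E(m_0)=E'(m_0)=0$. For every small $\kappa>0$ there is a smooth function $v$, vanishing for $f^2\ge m_0^2+\kappa$, such that $w+v>0$ and $(w+v)'<0$ on a neighborhood of $m_0$ independent of $\kappa$, and
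\[
\int_m^\infty\frac{m\,v(f)\,df}{f\sqrt{f^2-m^2}}=E(m)
\]
for all $m$ sufficiently close to $m_0$.
\end{lem}

\begin{proof}
Define
\[
G(m^2)=\rho\left(\frac{m^2-m_0^2}\kappa\right)\frac{E(m)}m,\qquad v(f)=-\frac{2f^2}\pi\int_0^\infty G'(f^2+s)\,\frac{ds}{\sqrt s}.
\]
With $f^2=m^2+s'$, the integral in the statement equals
\[
-\frac m\pi\int_0^\infty\!\!\int_0^\infty G'(m^2+s+s')\,\frac{ds\,ds'}{\sqrt{ss'}}=mG(m^2).
\]
Since $E$ vanishes to second order, $G'$ and $G''$ are bounded uniformly in $\kappa$. They are supported in an interval of length $2\kappa$. Hence $v$ and $v'$ are $O(\sqrt\kappa)$.
\end{proof}

\subsection{Closing up a surface}

The next lemma needs no convexity of the boundary. Related extension theorems are proved in \cite{CEG}.

\begin{lem}\label{lem:close}
A compact, connected, oriented, negatively curved surface with smooth boundary embeds isometrically in a closed, connected, oriented, negatively curved surface.
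\end{lem}

\begin{proof}
Near a boundary circle write the metric as $dr^2+j(r,s)^2ds^2$, with $r\le0$ and $s\in\mathbb R/\mathbb Z$. Negative curvature means $\partial_r^2j>0$. Extend $j$ to $r\le r_0$, for a small $r_0>0$, keeping $j>0$ and $\partial_r^2j>0$. Choose a smooth function $\varphi$ that vanishes for $r\le0$, has $\varphi''>0$ for $r>0$, and equals $e^r$ for $r\ge2$. For $r\geq0$ replace $j$ by $\rho(r/r_0)j+M\varphi$. If $M$ is large, this function is positive and has positive second derivative in $r$.

In the coordinate $z=Ms+ie^{-r}$, the end $r\ge2$ is the region $\operatorname{Im}z\le e^{-2}$ of the hyperbolic half-plane modulo $z\mapsto z+M$. Remove from it a large even number of equal half-discs centered on the real axis, consecutive ones meeting orthogonally. Do this for each boundary circle. What remains is compact, has right-angled geodesic polygons as its boundary, and is hyperbolic near them. Double it along every second side, and then double the result along its geodesic boundary.
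\end{proof}

\section{Long time trace expansion}\label{sec:trace}

Let $\Sigma_0$ be a compact subsurface, with smooth boundary, of a closed negatively curved surface $(\Sigma,g)$. We call it \emph{isolating} if no complete geodesic contained in $\Sigma_0$ touches $\partial\Sigma_0$. Let $V$ and $g_\theta$, $\theta\in I$, be as in Theorem \ref{thm:main}.

Let $\mathcal C$ be the set of oriented closed geodesics in $\Sigma_0$, iterates included. For $\gamma\in\mathcal C$ let $\ell_\gamma$, $\ell_\gamma^\#$ and $\mathcal P_\gamma$ be its length, primitive length and linearized return map, and put
\[
W_\gamma\coloneqq\ell^\#_\gamma\,|\det(1-\mathcal P_\gamma)|^{-1/2}.
\]
None of these depends on $\theta$. We study the wave trace near time $T$,
\begin{equation}\label{eq:F}
F_\theta(\lambda,T)\coloneqq\sum_j\int\rho(t-T)\,e^{it(\lambda_j(g_\theta)-\lambda)}dt .
\end{equation}

\begin{thm}\label{thm:trace}
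Let $\Sigma_0$ be isolating and $C_0>0$. Let $\zeta$ be a smooth function supported in the interior of $I$, with $\int\zeta=1$. Then for $2\le T\le C_0\ln\lambda$,
\[
\int\zeta(\theta)F_\theta(\lambda,T)\,d\theta=c_*\sum_{\gamma\in\mathcal C}W_\gamma\,\rho(\ell_\gamma-T)\,e^{-i\lambda\ell_\gamma}+O\Bigg(1+\frac{T^C}\lambda\sum_{\gamma\in\mathcal C,\ \ell_\gamma\le T+1}W_\gamma\Bigg),
\]
where $c_*\neq0$ is universal and $C$ is independent of $\lambda$ and $T$.
\end{thm}

\subsection{The parametrix}

We work on the universal cover $\tilde\Sigma$, with deck group $\Gamma$. Let $d=d_\theta(x,y)$ be the distance, and let $\xi:[0,1]\to\tilde\Sigma$ be the $g_\theta$-geodesic from $x$ to $y$. The Jacobian of the exponential map is $\Theta=J(1)\ge1$, where
\[
J''=qJ,\qquad q=-d^2K(\xi)\ge0,\qquad J(0)=0,\quad J'(0)=1 .
\]
Up to constants, the Hadamard coefficients are $\Theta^{-1/2}\alpha_k$, where $\alpha_0=1$ and
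\begin{equation}\label{eq:transport}
\alpha_{k+1}(x,y)=\int_0^1s^k\left[\Theta^{1/2}\Delta_y\left(\Theta^{-1/2}\alpha_k\right)\right](x,\xi(s))\,ds .
\end{equation}
Call a function of $(x,y,\theta)$ \emph{tame} if it and each of its covariant derivatives are bounded by polynomials in $d$.

\begin{lem}\label{lem:tame}
The functions $d^2$, $\ln\Theta$ and $\alpha_k$ are tame.
\end{lem}

\begin{proof}
Let $Y$ be an iterated covariant derivative of $\xi$ in the parameters $(x,y,\theta)$. Its values at $s=0,1$ are bounded. Differentiating the geodesic equation gives an inhomogeneous Jacobi equation
\[
Y''+\mathrm{Rm}(Y,\xi')\xi'=S.
\]
Here $S$ is a polynomial, with bounded tensor coefficients, in $\xi'$, the parameter derivatives of lower order, and their first derivatives in $s$. Since $K<0$, we have $|Y|''\ge-|S|$ in the sense of distributions. Thus
\[
\sup|Y|\le|Y(0)|+|Y(1)|+\sup|S|.
\]
The equation then bounds $Y''$, and hence $Y'$, at the cost of a factor $C(1+d^2)$. By induction all these fields are polynomially bounded in $d$. So $d^2=|\xi'|^2$ is tame, and so is $q$, uniformly in $s$.

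We claim that each parameter derivative $J_1$ of $J$ is bounded by $J$ times a polynomial in $d$. It has zero Cauchy data and solves $J_1''-qJ_1=S_1$, where $S_1$ obeys such a bound by induction. We have $(J_1/J)'=J^{-2}\int_0^sJS_1$, and $J$ is increasing, which proves the claim. Since also $0\leq\ln\Theta\le Cd$, the function $\ln\Theta$ is tame. The statement for $\alpha_k$ now follows from \eqref{eq:transport} by induction.
\end{proof}

Let $\mathcal K(x,y)$ be the kernel on $\tilde\Sigma$ of $2\int\rho(t-T)e^{-it\lambda}\cos(t\sqrt\Delta)\,dt$. It vanishes for $d>T+1$.

\begin{lem}\label{lem:kernel}
For each $M$, and $2\le T\le C_0\ln\lambda$,
\[
\mathcal K=\lambda^{1/2}(d\,\Theta)^{-1/2}e^{-i\lambda d}\left[c\,\rho(d-T)+\lambda^{-1}\mathsf a\right]+O(\lambda^{-M}).
\]
Here $c\ne0$ is universal and $\mathsf a$ is supported in $|d-T|\le1$. Each derivative of $\mathsf a$ in $(x,y,\theta)$ is bounded by a power of $T$.
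\end{lem}

\begin{proof}
The Hadamard construction \cite{Berard,Sogge} gives, for $t>0$,
\[
\cos(t\sqrt\Delta)(x,y)=\sum_{k=0}^nc_k\Theta^{-1/2}\alpha_k\;t\,(t^2-d^2)_+^{k-3/2}+r_n,\qquad c_0\ne0 .
\]
The remainder $r_n$ has zero Cauchy data. It solves the wave equation in $(t,y)$ with source a multiple of $\Delta_y(\Theta^{-1/2}\alpha_n)\,t\,(t^2-d^2)_+^{n-3/2}$. For $t\le T+1$, Lemma \ref{lem:tame} bounds the $C^{n-2}$ norm of this source by $O(T^{C_n})$. The source is supported in a ball of area $O(e^{CT})$.

The energy and Sobolev inequalities therefore give $\partial_t^pr_n=O(T^{C_n}e^{CT})$ for $p\le n-5$. It is essential that $C$ does not depend on $n$. After integration by parts in $t$, the contribution of $r_n$ to $\mathcal K$ is $O(T^{C_n}\lambda^{CC_0+5-n})$. This is $O(\lambda^{-M})$ for large $n$.

The $k$th term contributes the Fourier transform of $(t-d)_+^{k-3/2}$ multiplied by $\rho(t-T)\,t\,(t+d)^{k-3/2}$. This equals $\lambda^{1/2-k}e^{-i\lambda d}$ times an asymptotic series in $\lambda^{-1}$. The coefficients are multiples of the derivatives of the second factor at $t=d$, and the constants in the remainders are polynomial in $T$. Lemma \ref{lem:tame} gives the bounds on $\mathsf a$.
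\end{proof}

\subsection{Averaging the trace}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Choose $\chi\in C_c^\infty(\tilde\Sigma)$ whose $\Gamma$-translates sum to one. Replacing $\lambda_j$ by $-\lambda_j$ in \eqref{eq:F} gives a bounded sum, so
\[
F_\theta(\lambda,T)=\sum_{\gamma\in\Gamma}\int\chi(x)\,\mathcal K(x,\gamma x)\,d\mathrm{vol}_{g_\theta}(x)+O(1).
\]
Only $O(e^{CT})=O(\lambda^{CC_0})$ elements contribute. We may thus discard errors $O(\lambda^{-M})$ in each term, for $M$ large. In particular we replace $\mathcal K$ by the expression in Lemma \ref{lem:kernel}, and the identity element drops out.

For $\gamma\ne1$ the phase is $\Psi(x,\theta)=d_\theta(x,\gamma x)$. Let $z$ be the signed distance from $x$ to the axis of $\gamma$. Along each geodesic normal to the axis, $\Psi$ is a convex function of $z$ with minimum $\ell_\gamma$ at $z=0$. The second variation formula gives
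\begin{equation}\label{eq:hessian}
\partial_z^2\Psi\big|_{z=0}=\int_0^{\ell_\gamma}\left(Y'^2-KY^2\right)=\frac{|\det(1-\mathcal P_\gamma)|}{\ell_\gamma\,\Theta(x,\gamma x)},
\end{equation}
where $Y$ is the normal Jacobi field equal to one at both ends. The integral has a uniform positive lower bound. On the support of the amplitude we have $\ell_\gamma\le T+1$. Convexity and the bound on third derivatives from Lemma \ref{lem:tame} then yield
\begin{equation}\label{eq:gradient}
|\partial_z\Psi|\ge cT^{-C}\min(|z|,1).
\end{equation}

Each nontrivial conjugacy class of $\Gamma$ corresponds to exactly one oriented closed $g_\theta$-geodesic. Whether this geodesic belongs to $\mathcal C$ does not depend on $\theta$.

\emph{Classes outside $\mathcal C$.} There is $c_1>0$ such that every closed $g_\theta$-geodesic not in $\mathcal C$ meets $\{V\ge c_1\}$. Otherwise take a sequence of them on which $\max V\to0$, and on each a unit tangent vector based outside $\Sigma_0$. A limit of these vectors generates a complete geodesic in $\Sigma_0$ through a boundary point, contrary to assumption.

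By convexity, the segment from $x$ to $\gamma x$ passes within distance $|z|$ of each point of a period of the axis. If $|z|$ is less than a small constant, it therefore meets $\{V\ge c_1/2\}$. Since $V\ge0$, the first variation formula gives
\[
\partial_\theta\Psi=\int_{[x,\gamma x]}V\ge c_2>0 .
\]
Together with \eqref{eq:gradient} this shows that $|d_{x,\theta}\Psi|\ge cT^{-C}$ on the support of the amplitude. All derivatives of the phase are bounded by powers of $T$. So are those of the amplitude, apart from the factor $\lambda^{1/2}$. Integration by parts in $(x,\theta)$ shows that the averaged term is $O(\lambda^{-M})$.

\emph{Classes in $\mathcal C$.} Here we fix $\theta$. By \eqref{eq:gradient} we may insert the cutoff $\rho(z)$. The sum over a conjugacy class then unfolds to an integral over the collar $|z|\le1$ of a closed geodesic of length $\ell_\gamma^\#$. Apply stationary phase in $z$, with enough terms to make the remainder $O(\lambda^{-M})$. By \eqref{eq:hessian} the leading term is $c_*W_\gamma\rho(\ell_\gamma-T)e^{-i\lambda\ell_\gamma}$. The other terms are evaluated on the axis. By \eqref{eq:hessian} and the tameness of $\ln\Theta$ they are $O(T^C\lambda^{-1}W_\gamma)$.
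\end{proof}

\section{Eta remainder and eigenvalue clusters}\label{sec:remainder}

In this section the surface is fixed. We show that a small eta remainder implies \eqref{eq:onesided}, and that \eqref{eq:onesided} implies a small wave trace.

\subsection{Quasimodes}

Let $\mathcal V_r\subset L^2(X)$ be spanned by the pullbacks of the Laplace eigenfunctions with $|\lambda_j-r|\le1$.

\begin{lem}\label{lem:quasi}
For large $r$ there is a linear map $\mathcal Q:\mathcal V_r\to C^\infty(X;\mathbb C^2)$ such that
\[
\|\mathcal Qu\|=\big(1+O(r^{-2/5})\big)\|u\|,\qquad\big\|D(r)\mathcal Qu-\mathcal Q\big(\sqrt\Delta-r+\tfrac14\big)u\big\|=O(r^{-2/5})\|u\| .
\]
\end{lem}

\begin{proof}
Let $\|u\|=1$. We write $\tilde O$ for $L^2$ bounds that hold up to a fixed power of $\ln r$.

Let $\mathcal H_k=\ker(-ie_1-k)$. The operator $A=P-e_3$ maps $\mathcal H_k$ to $\mathcal H_{k+1}$ and is elliptic there, and $A^*=P+e_3$. The bracket relations give $AA^*-A^*A=2kK$ on $\mathcal H_k$. Put $Q_k=A^*A|_{\mathcal H_k}$, so that $Q_0=\Delta$, and let $A=UQ_k^{1/2}$ be the polar decomposition. Then
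\begin{equation}\label{eq:ladder}
Q_{k+1}U=UQ_k-2(k+1)KU .
\end{equation}
For $0\le k\le2\sqrt r\ln r$ define
\[
u_k=U^ku,\qquad u'=\frac{\Delta-r^2}{2r}u,\qquad u'_k=U^ku',\qquad\psi_k=2ru'_k-k(k+1)Ku_k,
\]
and let $\varepsilon_k=(Q_k-r^2)u_k-\psi_k$. Then $\varepsilon_0=0$, and \eqref{eq:ladder} gives
\begin{equation}\label{eq:errors}
\varepsilon_{k+1}=U\varepsilon_k+k(k+1)[K,U]u_k .
\end{equation}

Suppose that $\|\varepsilon_k\|\le r$. Then $(Q_k-r^2)u_k=\tilde O(r)$. Since $Q_k=-e_2^2-e_3^2-kK$, both $e_2u_k$ and $e_3u_k$ are $O(r)$. Hence also $(Q_k-r^2)Ku_k=\tilde O(r)$. Every smooth $\psi\in\mathcal H_k$ satisfies
\[
\|(U-r^{-1}A)\psi\|\le r^{-2}\|(Q_k-r^2)\psi\|,
\]
and $[K,A]$ is bounded. It follows that $[K,U]u_k=\tilde O(r^{-1})$. By \eqref{eq:errors} and induction, $\varepsilon_k=\tilde O(r^{1/2})$, and the preceding bounds hold for all $k$ in our range. By linearity they also hold for $u'$. The component of $u_k$ in $\ker Q_k$ is $\tilde O(r^{-1})$, so $\|u_k\|=1+\tilde O(r^{-1/2})$.

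Next write
\[
(Q_k^{1/2}-r)u_k=(Q_k^{1/2}+r)^{-1}(\psi_k+\varepsilon_k).
\]
We have $(Q_k-r^2)\psi_k=\tilde O(r^2)$, and $|(\sqrt t+r)^{-1}-(2r)^{-1}|\le r^{-3}|t-r^2|$ for $t\geq0$. So the right side is $\psi_k/2r+\tilde O(r^{-1/2})$. This determines both $Au_k=UQ_k^{1/2}u_k$ and $A^*u_{k+1}=Q_k^{1/2}u_k$. Define $u_k$ and $u'_k$ for negative $k$ in the same way, exchanging $A$ and $A^*$. For $|k|\le\sqrt r\ln r$ we obtain
\begin{align*}
Au_k&=\left(r-\frac{k^2K}{2r}\right)u_{k+1}+u'_{k+1}+\tilde O(r^{-1/2}),\\
A^*u_k&=\left(r-\frac{k^2K}{2r}\right)u_{k-1}+u'_{k-1}+\tilde O(r^{-1/2}).
\end{align*}
In each line, the errors for different $k$ are orthogonal.

Let $p_0(y)=\pi^{-1/4}e^{-y^2/2}$. If $p$ is a polynomial multiple of $p_0$, set
\[
[p]u\coloneqq r^{-1/4}\sum_{|k|\le\sqrt r\ln r}p(k/\sqrt r)\,u_k .
\]
We have $P=\frac12(A+A^*)$ and $e_3=\frac12(A^*-A)$. Taylor expansion of $p$ therefore gives, modulo $\tilde O(r^{-1/2})$,
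\begin{gather*}
(P-r)[p]u=\tfrac12[p'']u-\tfrac K2[y^2p]u+[p]u',\\
Z[p]u=\sqrt r\,[yp+p']u,\qquad Z^*[p]u=\sqrt r\,[yp-p']u .
\end{gather*}
Define
\[
\mathcal Qu\coloneqq\left([p_0]u,\ \frac{K-1}{4\sqrt r}\,[yp_0]u\right).
\]
Its norm is $1+\tilde O(r^{-1/2})$. By \eqref{eq:dirac}, the second component of $D(r)\mathcal Qu$ is $\tilde O(r^{-1/2})$. The first is $[p_0](u'+\frac14u)+\tilde O(r^{-1/2})$, because
\[
\frac{y^2-1}2-\frac{Ky^2}2+\frac{K-1}4(2y^2-1)+\frac{2+K}4=\frac14 .
\]
Finally, $u'=(\sqrt\Delta-r)u+O(r^{-1})$.
\end{proof}

\begin{prop}\label{prop:eta}
Let $0<\delta\le\frac25$. If $\mathcal R(h)=O(h^\delta)$, then \eqref{eq:onesided} holds.
\end{prop}

\begin{proof}
We first show that the analytic eigenvalue branches of $D(r)$ have slope $-1+O(r^{-1})$ while they lie in $[-2,2]$. If $(\psi_+,\psi_-)$ is the corresponding unit eigenvector, the slope is $-1+2\|\psi_-\|^2$. Taking the squared norm of the matrix term in \eqref{eq:dirac} gives
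\[
\|(P-r)\psi_-\|^2+\|Z^*\psi_-\|^2\le C+2\left|\langle[Z,P]\psi_+,\psi_-\rangle\right|.
\]
Since $[Z,P]=-e_3+iKe_1$, the right side is at most $C(1+\|Z\psi_-\|+\|Z^*\psi_-\|)$. Since $[Z,Z^*]=2P$, we also have
\[
\|Z^*\psi_-\|^2=\tfrac12\|Z^*\psi_-\|^2+\tfrac12\|Z\psi_-\|^2+r\|\psi_-\|^2+\langle(P-r)\psi_-,\psi_-\rangle .
\]
Together these give $r\|\psi_-\|^2\le C$, as required.

Now let $\lambda$ be large, $s\in[0,1]$ and $r=\lambda+\frac s2+\frac14$. Apply Lemma \ref{lem:quasi} to the eigenfunctions with $\lambda<\lambda_j\le\lambda+s$. By the min-max principle, $D(r)$ has at least $N(\lambda+s)-N(\lambda)$ eigenvalues of modulus at most $\frac s2+O(r^{-2/5})$. They all cross zero between parameters $r_\pm=r\pm\frac s2+O(r^{-2/5})$, which we choose with $D(r_\pm)$ invertible. Every crossing is downward. Hence \eqref{eq:aps} gives
\[
N(\lambda+s)-N(\lambda)\le|\mathrm{sf}|\le\frac{\area(\Sigma)}{2\pi}\lambda s+O(\lambda^{3/5})+\tfrac12\left|\eta(D(r_+))-\eta(D(r_-))\right|.
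\]
By assumption $\eta(D(r))=\eta_\infty r+O(r^{1-\delta})$, and \eqref{eq:onesided} follows.
\end{proof}

\subsection{A one-sided Tauberian argument}

Write $F(\lambda,T)$ for the trace \eqref{eq:F} of the fixed metric.

\begin{lem}\label{lem:tauber}
Let $0<\delta<1$. If \eqref{eq:onesided} holds, then $|F(\lambda,T)|\le CT\lambda^{1-\delta}$ for all $\lambda\ge1$ and $T\ge2$.
\end{lem}

\begin{proof}
Extend $\mathcal E$ by zero to the negative axis. Put $s=T^{-1}$ and $\nu(y)=\mathcal E(y+s)-\mathcal E(y)$, so that $\nu(y)\le C\langle y\rangle^{1-\delta}$. Choose a Schwartz function $\varphi\ge0$, positive on $[0,1]$, whose Fourier transform is supported close to zero. The short time wave trace expansion \cite{Hormander,DG} gives $\int\varphi(y-z)\,d\mathcal E(y)=O(1)$, uniformly in $z\in\mathbb R$. Hence $\int\varphi(y-z)\nu(y)\,dy=O(1)$. With the upper bound on $\nu$, this gives
\begin{equation}\label{eq:L1}
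\int_z^{z+1}|\nu(y)|\,dy\le C\langle z\rangle^{1-\delta}.
\end{equation}
Now set
\[
\Phi(y)=\int\rho(t-T)e^{ity}dt,\qquad\Phi_1(y)=\int\rho(t-T)\frac{it}{1-e^{-ist}}\,e^{ity}dt .
\]
Then $\Phi(y)=\int_0^s\Phi_1(y-u)\,du$. Also $|\Phi_1(y)|\le CT\langle y\rangle^{-3}$, since $\frac12\le st\le\frac32$ on the support of the integrand. As $\int_{\mathbb R}\Phi(y-\lambda)\,y\,dy=0$, we get
\[
F(\lambda,T)=\int\Phi(y-\lambda)\,d\mathcal E(y)+O(1)=\int\Phi_1(y-\lambda)\,\nu(y)\,dy+O(1).
\]
The lemma follows from \eqref{eq:L1}.
\end{proof}

\section{Examples with resonant lengths}\label{sec:examples}

Fix a large integer $B$ and define
\[
\tau=20B+2,\qquad \mu+\mu^{-1}=\tau\ \ (\mu>1),\qquad b=\sqrt{\frac{\tau+2}{\tau-2}},\qquad\beta=\frac{2\ln B}{\ln\mu}-1 .
\]
Then $20B+1<\mu<20B+2$. Hence $0<\beta<1$, and $\beta\to1$ as $B\to\infty$. Constants below may depend on $B$.

\subsection{An annulus with linear return map}

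\begin{prop}\label{prop:annulus}
There is a negatively curved annulus $\mathcal A$ around a closed geodesic $\gamma_0$, of some length $\ell_0$, with the following properties. Near one point of $\gamma_0$ the metric has the form \eqref{eq:warped}, and $\gamma_0$ turns at $(f,\phi)=(b,0)$. Suppose that a geodesic close to $\gamma_0$ turns at $(b+x,\phi)$, and one circuit later at $(b+x',\phi')$. Then
\begin{equation}\label{eq:linear}
2b\phi=\frac\tau2x-x',\qquad2b\phi'=x-\frac\tau2x',
\end{equation}
and its length between these two points is
\begin{equation}\label{eq:time}
\ell_0+b(\phi'-\phi)+\tfrac12(x'\phi'-x\phi).
\end{equation}
\end{prop}

\begin{proof}
In the upper half-plane take the geodesic $|z-b|=1$, traversed from right to left. Let $p_1=b+i$. Let $p_2$ be the later point at which the geodesic is tangent to a ray from the origin, so that $|p_2|^2=b^2-1$. Translations and dilations give two coordinate systems of the form \eqref{eq:warped} on $\operatorname{Re}z>0$:
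\[
f_1=\frac1{\operatorname{Im}z},\quad\phi_1=b-\operatorname{Re}z;\qquad\qquad f_2=\frac{|z|}{\operatorname{Im}z},\quad\phi_2=\ln\frac{|p_2|}{|z|}.
\]
Our geodesic turns at $p_j$ in the $j$th system. A nearby semicircle with center $c$ and radius $\varrho$ has momenta $m_1=1/\varrho$ and $m_2=c/\varrho$. It turns where $\operatorname{Re}z=c$ and where $|z|^2=c^2-\varrho^2$, respectively. These points have
\begin{equation}\label{eq:hypturn}
\phi_1=b-\frac{m_2}{m_1},\qquad\phi_2=\ln m_1-\frac12\ln\frac{m_2^2-1}{b^2-1}.
\end{equation}

Apply Lemma \ref{lem:abel} in the two systems, at $m_0=1$ and $m_0=b$, to
\[
E_1(m)=b\,\frac{m-1-\ln m}m,\qquad E_2(m)=\frac12\ln\frac{m^2-1}{b^2-1}-\frac{b(m-b)}{b^2-1}.
\]
Both vanish to second order at these points. We restrict to a thin strip around the arc $p_1p_2$, extended slightly at both ends. On this arc $f_j$ has a strict minimum at $p_j$. So if $\kappa$ and the width of the strip are small, the two changes of metric take place in disjoint neighborhoods of $p_1$ and $p_2$. The result is a smooth, negatively curved metric on the strip.

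Consider a geodesic of the new metric which agrees, between these neighborhoods, with the semicircle of momenta $m_1,m_2$. By \eqref{eq:clairaut} its turning points are obtained from \eqref{eq:hypturn} by subtracting $E_1(m_1)$ from $\phi_1$ and adding $E_2(m_2)$ to $\phi_2$. They thus satisfy
\begin{equation}\label{eq:half}
m_1\phi_1=b\ln m_1-(m_2-b),\qquad\phi_2=\ln m_1-\frac{b(m_2-b)}{b^2-1}.
\end{equation}
For $\kappa$ small relative to the width, the geodesic with $(m_1,m_2)=(1,b)$ stays in the strip, since the change of metric is $C^1$-small. It meets $\{\phi_1=0\}$ and $\{\phi_2=0\}$ orthogonally.

Cut the strip along these two curves and double it across both. The double is smooth, because the metric near $p_j$ does not depend on $\phi_j$. The geodesic just described doubles to a closed geodesic $\gamma_0$. Let $\mathcal A$ be a thin neighborhood of $\gamma_0$, with coordinates $(f,\phi)=(f_2,\phi_2)$ near $p_2$.

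A geodesic as in the statement turns near $p_1$ at some point $(m_1,\phi_1)$. Its second half satisfies \eqref{eq:half} with $(m_2,\phi_2)=(b+x',\phi')$. Its first half, reflected and reversed, satisfies \eqref{eq:half} with $-\phi_1$ in place of $\phi_1$ and $(m_2,\phi_2)=(b+x,-\phi)$. Therefore
\[
x+x'=2b\ln m_1,\qquad\phi'=\ln m_1-\frac{bx'}{b^2-1},\qquad-\phi=\ln m_1-\frac{bx}{b^2-1}.
\]
Since $2b^2/(b^2-1)=1+\tau/2$, this is \eqref{eq:linear}.

The unit tangent vectors at turning points form a section of the geodesic flow, on which the Liouville form restricts to $(b+x)\,d\phi$. The differential of the return time is therefore $(b+x')\,d\phi'-(b+x)\,d\phi$. The return map is linear, so integration along rays from $(x,\phi)=0$ gives \eqref{eq:time}.
\end{proof}

The return map \eqref{eq:linear} has determinant one and trace $\tau$. Its eigenvalues are $\mu^{\pm1}$.

\subsection{The horseshoe}

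We take $\mathcal A$ thin, and then take $\epsilon>0$ small with $\epsilon^{-1}\in\mathbb N$. Put $\sigma=2b\epsilon/(\mu-\mu^{-1})$, and consider the disjoint intervals
\[
I_s=\left\{f\ \middle|\ \left|\frac{b-f}\sigma-s\right|<\frac14\right\},\qquad s=1,\dots,B .
\]
Remove the segment $\{\phi=0\}$ from $\mathcal A$. For each $s$, reconnect the two edges by the rectangle $I_s\times[0,\epsilon s]$, carrying the same metric \eqref{eq:warped}. Its side $\phi=0$ is attached to the edge at which $\gamma_0$ arrives, and its side $\phi=\epsilon s$ to the other edge. Both attachments preserve $f$. We obtain an open, connected, oriented surface $\Omega$ with a smooth metric of negative curvature.

\begin{prop}\label{prop:horseshoe}
The complete geodesics of $\Omega$ all lie in one compact subset. Up to reversal, they correspond bijectively to sequences $(s_i)\in\{1,\dots,B\}^{\mathbb Z}$ modulo shifts. An $n$-periodic sequence gives a closed geodesic $\gamma$ of $n$ circuits, with
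\begin{align}
|\det(1-\mathcal P_\gamma)|&=\mu^n+\mu^{-n}-2,\label{eq:det}\\
\ell_\gamma&=n\ell_0+b\epsilon\sum_{i=1}^ns_i-b\epsilon^2\sum_{i,j=1}^nG_n(|i-j|)\,s_is_j,\label{eq:length}
\end{align}
where
\[
G_n(j)=\frac{\mu^{n/2-j}+\mu^{j-n/2}}{(\mu-\mu^{-1})(\mu^{n/2}-\mu^{-n/2})}.
\]
\end{prop}

\begin{proof}
Near the cut, a geodesic of momentum zero leaves $\Omega$. Along any other, $\phi$ is strictly monotone. A complete geodesic entering this region therefore crosses it from one end to the other, through exactly one rectangle. Its arcs between rectangles lie in $\mathcal A$, and their lengths have a lower bound independent of the width of $\mathcal A$. Since $\mathcal A$ is thin, these arcs are $C^1$-close to $\gamma_0$ or to its reverse. After a reversal if necessary, the geodesic thus makes infinitely many circuits in both time directions, and Proposition \ref{prop:annulus} applies to each.

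Let $s_i$ label the rectangle used on the $i$th passage, and let $b+x_i$ be the momentum there. The coordinate $\phi$ may be continued through the rectangle from the incoming side or from the outgoing side. Let $\phi_i^-$ and $\phi_i^+$ be the resulting coordinates of the turning point, so that
\begin{equation}\label{eq:kick}
\phi_i^--\phi_i^+=\epsilon s_i .
\end{equation}
The return map \eqref{eq:linear} sends $(x_i,\phi_i^+)$ to $(x_{i+1},\phi^-_{i+1})$. So \eqref{eq:kick} reads
\begin{equation}\label{eq:cat}
x_{i+1}-\tau x_i+x_{i-1}=2b\epsilon s_i .
\end{equation}
Modulo $2b\epsilon\mathbb Z$, this is the cat map of trace $\tau$. Its only bounded solution is $x_i=-\sigma\sum_j\mu^{-|j|}s_{i+j}$, which satisfies
\begin{equation}\label{eq:aperture}
0\le-\frac{x_i}\sigma-s_i\le\frac{2B}{\mu-1}<\frac1{10}.
\end{equation}

Conversely, given $(s_i)$, define $x_i$ by this formula and $\phi_i^\pm$ by \eqref{eq:linear}. These numbers are $O(\epsilon)$ and satisfy \eqref{eq:kick}. The corresponding arcs stay within $O(\epsilon)$ of $\gamma_0$. Within distance $O(\epsilon)$ of the $i$th turning point they have $f=b+x_i+O(\epsilon^2)$. By \eqref{eq:aperture}, this value lies in a fixed compact subinterval of $I_{s_i}$. So the arcs join to form a complete geodesic, contained in a compact subset of $\Omega$ independent of the sequence.

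The passage \eqref{eq:kick} is a translation and does not affect the linearized return map. This gives \eqref{eq:det}. Summing \eqref{eq:time} over a period and using \eqref{eq:kick}, we get
\begin{equation}\label{eq:sumlength}
\ell_\gamma=n\ell_0+\epsilon\sum_{i=1}^n\left(b+\frac{x_i}2\right)s_i .
\end{equation}
For a periodic sequence, summing the geometric series gives $x_i=-2b\epsilon\sum_{j=1}^nG_n(|i-j|)s_j$. This proves \eqref{eq:length}.
\end{proof}

Choose a compact, connected subsurface $\Sigma_0\subset\Omega$, with smooth boundary, whose interior contains all these geodesics. It is isolating in any surface containing it. Let $\mathcal C_n\subset\mathcal C$ consist of its oriented closed geodesics of $n$ circuits.

\begin{lem}\label{lem:resonance}
Uniformly for $\gamma\in\mathcal C_n$ one has $\ell_\gamma=n\ell_0(1+O(\epsilon))$, and
\begin{equation}\label{eq:weight}
\sum_{\gamma\in\mathcal C_n}W_\gamma\asymp\mu^{n\beta/2}.
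\end{equation}
Moreover, there are numbers $\Lambda_k\asymp\mu^k$ such that
\begin{equation}\label{eq:resonance}
\Lambda_k(\ell_\gamma-2k\ell_0)\in2\pi\mathbb Z,\qquad\forall\gamma\in\mathcal C_{2k}.
\end{equation}
\end{lem}

\begin{proof}
The first statement follows from \eqref{eq:sumlength}. There are $B^n$ sequences of period $n$. One of least period $n'$ has exactly $n'$ shifts, and its geodesic has $\ell_\gamma^\#\asymp n'$. With \eqref{eq:det}, the sum in \eqref{eq:weight} is therefore comparable to $B^n\mu^{-n/2}=\mu^{n\beta/2}$.

The numbers $\tau_j=\mu^j+\mu^{-j}$ are integers, and
\[
G_{2k}(j)=\frac{\tau_{k-j}}{\tau_{k+1}-\tau_{k-1}}.
\]
Since $\epsilon^{-1}\in\mathbb N$, formula \eqref{eq:length} gives \eqref{eq:resonance} with $\Lambda_k=2\pi(\tau_{k+1}-\tau_{k-1})/(b\epsilon^2)$.
\end{proof}

Thus a family of closed geodesics of total weight about $\Lambda_k^\beta$ is exactly in phase at the frequency $\Lambda_k$.

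\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $B$ so that $\beta>1-\delta/2$. Then choose $\epsilon$ so small that
\[
|\ell_\gamma-n\ell_0|\le\frac{\delta}{10}\,n\ell_0,\qquad\forall\gamma\in\mathcal C_n .
\]
Let $\Sigma_0$ be as above, and let $k$ be large. By \eqref{eq:weight} and the pigeonhole principle there is a $T$, with $|T-2k\ell_0|\le\delta k\ell_0/5$, such that
\begin{equation}\label{eq:lower}
\sum_{\gamma\in\mathcal C_{2k}}W_\gamma\,\rho(\ell_\gamma-T)\ge ck^{-1}\Lambda_k^\beta .
\end{equation}
A geodesic in $\mathcal C$ of length at most $T+1$ makes at most $2k(1+\delta/4)+C$ circuits. So \eqref{eq:weight} also gives
\begin{equation}\label{eq:upper}
\sum_{\gamma\in\mathcal C,\ \ell_\gamma\le T+1}W_\gamma\le C\Lambda_k^{\beta+\delta/4}.
\end{equation}

We must exclude cancellation by geodesics with other numbers of circuits. Put
\[
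H(\lambda)=\sum_{\gamma\in\mathcal C}W_\gamma\,\rho(\ell_\gamma-T)\,e^{-i\lambda(\ell_\gamma-2k\ell_0)},\qquad L=\left\lceil\Lambda_k^{\delta/2}\right\rceil .
\]
The Fej\'er kernel $\sum_{|j|<L}(1-|j|/L)e^{-ijt}$ is nonnegative and equals $L$ on $2\pi\mathbb Z$. By \eqref{eq:resonance} and \eqref{eq:lower},
\[
\sum_{|j|<L}\left(1-\frac{|j|}L\right)H(j\Lambda_k)\ge cLk^{-1}\Lambda_k^\beta .
\]
By \eqref{eq:upper}, the term $H(0)$ is at most half of the right side. Also $H(-\lambda)=\overline{H(\lambda)}$. Hence there is $\lambda=j\Lambda_k$, with $1\le j<L$, such that
\[
|H(\lambda)|\ge\tfrac c2\,k^{-1}\Lambda_k^\beta .
\]

Let $I'\subset I$ be any open interval, and choose $\zeta\in C_c^\infty(I')$ nonnegative with $\int\zeta=1$. Since $T=O(\ln\lambda)$, Theorem \ref{thm:trace} applies. By \eqref{eq:upper} its error term is $o(k^{-1}\Lambda_k^\beta)$. So for every large $k$ there is $\theta\in I'$ with
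\[
|F_\theta(\lambda,T)|\ge c'k^{-1}\Lambda_k^\beta .
\]
On the other hand $\lambda\le\Lambda_k^{1+\delta/2}$, and therefore
\[
T\lambda^{1-\delta}\le Ck\Lambda_k^{1-\delta/2}=o\big(k^{-1}\Lambda_k^\beta\big).
\]
It follows that for each $M\in\mathbb N$ the set
\[
\left\{\theta\in I\ \middle|\ |F_\theta(\lambda,T)|>MT\lambda^{1-\delta}\text{ for some }\lambda\ge1,\ T\ge2\right\}
\]
is dense. It is open, since $F_\theta(\lambda,T)$ is continuous in $\theta$. The intersection of these sets is residual. By Lemma \ref{lem:tauber}, the bound \eqref{eq:onesided} fails at each of its points.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:eta} and \ref{thm:weyl}]
We may assume $\delta\le\frac25$. Embed the surface $\Sigma_0$ of Theorem \ref{thm:main} in a closed negatively curved surface by Lemma \ref{lem:close}. Choose any smooth $V\ge0$ with zero set $\Sigma_0$. The metric $g_\theta$ is negatively curved for small $\theta$, and Theorem \ref{thm:main} provides such a $\theta$ for which \eqref{eq:onesided} fails. For this metric $\mathcal E(\lambda)$ is not $O(\lambda^{1-\delta})$. By Proposition \ref{prop:eta}, $\mathcal R(h)$ is not $O(h^\delta)$.
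\end{proof}

\end{document}
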